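\documentclass[11pt, oneside]{amsart}
\usepackage{amssymb, amsmath, amsthm, hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{conv}[lemma]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\matP}{\mathbb{P}}
\newcommand{\matE}{\mathbb{E}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calM}{\mathcal{M}}

\title{Escape and trapping of random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that one can add edges of bounded length to a Cayley graph of the mapping class group of a surface of genus at least $3$ so that the simple random walk stays at bounded expected distance from its starting point in the curve graph. Hence tame Markov chains on acylindrically hyperbolic groups need not make linear progress, which settles a problem left open by work of Goldsborough and Sisto. For the closed surface of genus $2$ we show instead that all tame Markov chains make linear progress, and we decide between the two behaviours for every surface of complexity at least $2$ but one.

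As a further application, mapping class groups in genus at least $3$, as well as $Out(F_n)$ and $SL_n(\Z)$ for $n\geq 6$, are bi-Lipschitz equivalent to graphs without non-constant bounded harmonic functions.
\end{abstract}

\maketitle

\section{Introduction}

A simple random walk on a mapping class group moves away at linear speed in the curve graph, and its position is pseudo-Anosov with probability tending to $1$ \cite{Ma-lin,Ma-exp}. It also stays close to geodesics of the group \cite{Si-track}. This paper is about whether the first of these facts, on which the others rely, is a feature of the coarse geometry of the group alone.

A framework for such questions was proposed by Goldsborough and Sisto \cite{GS}. They replace random walks by \emph{tame} Markov chains (Definition \ref{tame}), a class which is preserved by bijective quasi-isometries. They prove that tame chains make linear progress in a suitable hyperbolic space for several families of groups, including non-elementary hyperbolic and relatively hyperbolic groups and acylindrically hyperbolic $3$-manifold groups. Their work leaves open whether this holds for all acylindrically hyperbolic groups, and in particular for mapping class groups acting on curve graphs. For the latter, and for many other hierarchically hyperbolic groups, linear progress was later obtained in \cite{GHPS} under the additional assumption that the chain is quasi-homogeneous. Tame chains with unusual behaviour were constructed on free groups in \cite{GZ}, but these do make linear progress.

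We show that the answer is negative, even for simple random walks on graphs. By an \emph{enlargement} of a finitely generated group we mean a graph obtained from one of its locally finite Cayley graphs by adding edges between vertices at uniformly bounded distance. An enlargement has bounded valence and is bi-Lipschitz equivalent to the group. If the group is non-amenable, the simple random walk on any enlargement is tame.

Let $\Sigma_{g,p}$ be the connected orientable surface of genus $g$ with $p$ punctures. Its complexity is $\xi=3g+p-3$. We write $\calM(\Sigma)$ for the mapping class group and $\calC(\Sigma)$ for the curve graph.

\begin{thm}\label{main}
Let $\Sigma=\Sigma_{g,p}$ have complexity $\xi\geq 2$.
\begin{enumerate}
\item If $\xi\leq 3$, then every tame Markov chain on $\calM(\Sigma)$ makes linear progress in $\calC(\Sigma)$.
\item If $\xi\geq 4$ and $(g,p)\neq(2,1)$, then there are a curve $o$ and an enlargement of $\calM(\Sigma)$ whose simple random walk $\{X_n\}$, started at $1$, satisfies
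$$\matP[X_no=o]\geq 0.99\quad\text{and}\quad \matE[d_{\calC(\Sigma)}(o,X_no)]\leq 1\quad\text{for all } n.$$
\end{enumerate}
\end{thm}

Thus, among closed hyperbolic surfaces, linear progress holds for all tame chains exactly in genus $2$. Part (2) also shows that quasi-homogeneity cannot be dropped from \cite{GHPS}, and that a tame chain can be reducible with high probability at all times. To our knowledge part (1) is new as well. We do not decide the case of $\Sigma_{2,1}$.

Part (2) comes from an algebraic criterion.

\begin{thm}\label{trap}
Let $G$ be a finitely generated group with a word metric $d$. Suppose that $H_0,H_1<G$ are free of rank $2$, that they commute with each other, and that their centralisers together generate $G$. Then for all $\delta>0$ and $k\geq 1$ there is an enlargement of $G$ whose simple random walk, started at $1$, satisfies
$$\matP[d(X_n,H_1)\geq t]\leq \delta t^{-k}\quad\text{for all } n\geq 0,\ t\geq 1.$$
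\end{thm}

The subgroup $H_0\times H_1$ has bounded orbits in every acylindrical action of $G$ on a hyperbolic space \cite{Os}, so one chain fails to make progress in all such actions at once. The theorem also applies to $Aut(F_n)$, $Out(F_n)$ and $SL_n(\Z)$ for $n\geq 5$.

Our last result concerns the Poisson boundary. A graph is \emph{Liouville} if all its bounded harmonic functions are constant. Cayley graphs of non-amenable groups are never Liouville, and for mapping class groups the Poisson boundary was identified in \cite{KM}. The Liouville property is known to be unstable under quasi-isometries of general graphs \cite{Ly,Ben}, and there are non-amenable Liouville graphs \cite{BK}. The graphs in those papers are built for the purpose. We find both phenomena in the bi-Lipschitz classes of familiar groups.

\begin{thm}\label{liouville}
Let $G$ be $\calM(\Sigma_{g,p})$ with $g\geq 3$, or one of $Aut(F_n)$, $Out(F_n)$, $SL_n(\Z)$ with $n\geq 6$. Then $G$ has a Liouville enlargement.
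\end{thm}

\section{Outline}

Our proof of linear progress adapts the projections estimate of Sisto \cite[Lemma 4.4]{Si-track}. There, a short piece of a sample path is replaced by one that turns away from a given direction. The replacement is bounded-to-one, and so following that direction for long is exponentially unlikely.

\subsection{Turning away} For Theorem \ref{main}(1) we combine this idea with divergence and drift estimates, as in \cite{Si-track}. The difficulty is that a Markov chain which has turned away might later come back, and the quadratic divergence of the mapping class group is too weak to prevent this. We therefore work in the pants graph. Tame chains have positive drift there, because twisting creates few group elements, and for $\xi\leq3$ the pants graph is relatively hyperbolic.

\subsection{Turning back} For Theorem \ref{trap} we add edges that make the walk turn back. Write the current position as a word, and let $s$ be its last letter. We allow the walk to cancel $s$ while multiplying by any one of $3^L$ elements of a free group commuting with $s$. These moves are bounded-to-one, with a bound independent of $L$, so almost all edges at a vertex are of this kind. The extra letters have to be cancelled later, but they cost only a polynomial in $L$. Descending in one tree while climbing in another is the mechanism behind the drift on Diestel--Leader graphs \cite{DL}; here it is iterated through arbitrarily many product regions.

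\subsection{Forgetting} For Theorem \ref{liouville} we trap the walk near a product $A\times B$ of free groups. It then alternates between erasing its $B$-coordinate while writing in $A$, and the reverse. What is written does not depend on what is erased, and this lets us couple walks with different starting points.

\section{Tame Markov chains}

We denote by $X^x_n$ the position at time $n$ of a Markov chain started at $x$. The following definition is from \cite{GS}.

\begin{defn}\label{tame}
A Markov chain on a finitely generated group $G$ is \emph{tame} if the following hold.
\begin{enumerate}
\item Its jumps have uniformly bounded length.
\item There are $C$ and $\rho<1$ so that $\matP[X_n^x=y]\leq C\rho^n$ for all $x,y,n$.
\item For each $u\in G$ there are $\epsilon_u>0$ and $n_u$ so that for each $x\in G$ we have $\matP[X^x_n=xu]\geq\epsilon_u$ for some $n\leq n_u$.
\end{enumerate}
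If $G$ acts on a metric space with basepoint $o$, the chain makes \emph{linear progress} there if for some $C$ and all $x,n$ we have
$$\matP[d(xo,X_n^xo)\leq n/C]\leq Ce^{-n/C}.$$
\end{defn}

\begin{lemma}
The simple random walk on an enlargement of a non-amenable group is tame.
\end{lemma}

\begin{proof}
The graph has bounded valence, has edges of bounded length and contains a Cayley graph. This gives (1) and (3). It also gives a positive Cheeger constant, so the Markov operator has norm $\rho<1$ on the $\ell^2$-space weighted by the degrees \cite[Theorem 10.3]{Wo}. Hence $\matP[X^x_n=y]\leq(\deg y/\deg x)^{1/2}\rho^n$.
\end{proof}

\section{Linear progress in low complexity}

In this section we prove Theorem \ref{main}(1).

\begin{conv}
We fix $\Sigma$ with $\xi\in\{2,3\}$ and a tame chain on $G=\calM(\Sigma)$. Let $\calP$ be the pants graph and $\calC$ the curve graph. We fix a pants decomposition and one of its curves, and use the orbit maps to regard elements of $G$ as points of $\calP$ and of $\calC$. Gromov products $(x|y)_z$ are taken in $\calC$. The constants $C,c>0$ depend only on these data and may change from one occurrence to the next.
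\end{conv}

\subsection{Results from the literature}

The action of $G$ on $\calP$ is cobounded, and $\calC$ has infinite diameter \cite{MM1}. Choosing a curve in each pants decomposition gives a projection $\calP\to\calC$ that increases distances by at most an additive constant.

We also use the marking graph of \cite{MM2}. It has bounded valence, and $G$ acts on it properly and cocompactly. Each marking has a base pants decomposition. An edge is either a twist or half-twist about a base curve, or a flip, which moves the base along an edge of $\calP$. We need the following properties of hierarchy paths.

\begin{thm}[{\cite[Theorem 6.10 and Section 8]{MM2}}, see also \cite{Br,BM}]\label{hier}
There is $C$ so that any two markings are joined by a $(C,C)$-quasi-geodesic edge path of the marking graph with the following properties. The sequence of its bases, with consecutive repetitions deleted, is a $(C,C)$-quasi-geodesic of $\calP$. The projection of this sequence to $\calC$ lies in the $C$-neighbourhood of a geodesic joining the projections of its endpoints.
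\end{thm}

For $\xi=2$ the graph $\calP$ is hyperbolic \cite{BF}. For $\xi=3$ it is relatively hyperbolic, and each peripheral set consists of the pants decompositions containing a certain curve \cite{BM} (see also \cite{Ru}). In particular, peripheral sets have uniformly bounded projection to $\calC$.

A geodesic $[x,y]$ of a relatively hyperbolic space has a subset $trans([x,y])$ of \emph{transient} points, which contains $x$ and $y$. In the hyperbolic case we take the whole geodesic. We use two of its properties, see \cite{Si-rh} and \cite[Lemma 3.3]{Si-track}.

\begin{lemma}\label{trans}
There is $D\geq 1$ so that the following hold.
\begin{enumerate}
\item In any geodesic triangle of $\calP$, the transient set of a side is contained in the $D$-neighbourhood of the transient sets of the other two.
\item The non-transient points of a geodesic are covered by disjoint subgeodesics, each contained in the $D$-neighbourhood of a peripheral set.
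\end{enumerate}
\end{lemma}

\subsection{Divergence}

For $x,y,z\in\calP$, let $\langle x,y\rangle_z$ be the infimum of $d_\calP(z,trans([x,y]))$ over all geodesics $[x,y]$. This quantity is $G$-invariant, and Lemma \ref{trans}(1) gives
\begin{equation}\label{ultra}
\langle x,y\rangle_z\geq\min\{\langle x,w\rangle_z,\langle w,y\rangle_z\}-D.
\end{equation}
Fix $a>0$ with $e^{2aD}\leq 2$. The next lemma is a summed form of \cite[Lemma 4.3]{Si-track}. Its proof is the usual chain argument for visual metrics.

\begin{lemma}\label{div}
If $x_0,\dots,x_n\in\calP$ satisfy $d_\calP(x_{i-1},x_i)\leq J$, then for all $z$
$$e^{-a\langle x_0,x_n\rangle_z}\leq 2e^{aJ}\sum_{i=0}^n e^{-ad_\calP(z,x_i)}.$$
\end{lemma}

\begin{proof}
The case $n=0$ is clear. For $n\geq 1$ set $f(x,y)=e^{-a\langle x,y\rangle_z}$ and $\sigma=\sum f(x_{i-1},x_i)$. We claim that $f(x_0,x_n)\leq 2\sigma$. Cut the sequence into an initial part, a single step and a final part, where the first and last may be absent and each contributes at most $\sigma/2$ to the sum. By induction, $f$ is at most $\sigma$ on the endpoints of each part. Two uses of \eqref{ultra} give $f(x_0,x_n)\leq e^{2aD}\sigma\leq2\sigma$. To conclude, note that $\langle x_{i-1},x_i\rangle_z\geq d_\calP(z,x_i)-J$.
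\end{proof}

\begin{lemma}\label{compare}
There is $R_0$ with the following properties.
\begin{enumerate}
\item $(x|y)_z\leq 2\langle x,y\rangle_z+R_0$ for all $x,y,z\in G$.
\item For each $R$ there are $u_1,u_2\in G$ with $d_\calP(1,u_i)\geq R$ and $\langle u_1,u_2\rangle_1\leq R_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Join $x$ to $y$ by the quasi-geodesic of $\calP$ given by Theorem \ref{hier}. Projecting to $\calC$, we see that all its vertices are at distance at least $(x|y)_z-C$ from $z$. For each $t$, at most $C(t+1)$ of them are within distance $t$ of $z$. So the sum in Lemma \ref{div} is at most $Ce^{-a(x|y)_z/2}$.

(2) Take $g$ with $d_\calC(1,g)$ very large, and a geodesic from $1$ to $g$ in $\calP$. By Lemma \ref{trans}(2), the projection of its transient set to $\calC$ has uniformly bounded gaps. Hence some transient point is far from both endpoints in $\calC$, and so also in $\calP$. Choose $h\in G$ uniformly close to this point in $\calP$, and let $u_1=h^{-1}$, $u_2=h^{-1}g$.
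\end{proof}

\subsection{Drift in the pants graph}

\begin{lemma}\label{drift}
There are $C,c>0$ so that $\matP[d_\calP(z,X^x_n)\leq cn]\leq Ce^{-cn}$ for all $x,z\in G$ and all $n$.
\end{lemma}

\begin{proof}
We claim that for each $\delta>0$ there is $\eta>0$ so that, for large $n$,
\begin{equation}\label{count}
\#\{g\in G: |g|\leq n,\ d_\calP(1,g)\leq\eta n\}\leq e^{\delta n}.
\end{equation}
Fix a marking $\mu$. For $g$ as above, Theorem \ref{hier} joins $\mu$ to $g\mu$ by a path of length at most $M=\lceil Cn\rceil$ with $k-1$ flips, where $k\leq C\eta n+C$. Twists about the base curves commute, so a run of $l$ twist moves from a given marking has at most $C(l+1)^\xi$ possible endpoints. There are $\binom{M+k}{k}$ choices for the lengths of the $k$ runs. By the inequality of arithmetic and geometric means, the number of possible $g\mu$ is at most
$$\sum_{1\leq k\leq C\eta n+C}\binom{M+k}{k}C^k\Big(\frac Mk+1\Big)^{\xi k}\leq e^{C\eta\log(1/\eta)n}$$
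for small $\eta$ and large $n$. The stabiliser of $\mu$ is finite, so \eqref{count} follows.

Let $J$ bound the word length of the jumps. If $w,w'$ are possible values of $X_n^x$ within distance $\eta Jn$ of $z$ in $\calP$, then $|w^{-1}w'|\leq 2Jn$ and $d_\calP(1,w^{-1}w')\leq 2\eta Jn$. So for large $n$ there are at most $e^{2\delta Jn}$ such values. Each has probability at most $C\rho^n$, and we choose $\delta$ with $e^{2\delta J}\rho<1$.
\end{proof}

\subsection{Projections estimate}

We can now show that the chain is unlikely to travel far towards any given point, even when it runs forever.

\begin{lemma}\label{proj}
There is $C$ so that for all $x,z\in G$ and $t\geq 0$
$$\matP\Big[\sup_n\, (z|X^x_n)_x\geq t\Big]\leq Ce^{-t/C}.$$
\end{lemma}

\begin{proof}
We first find $C_1,c_1>0$ so that for all $x,z$
\begin{equation}\label{escape}
\matP\Big[\sup_n\,(z|X_n^x)_x\leq C_1\Big]\geq c_1.
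\end{equation}
Let $J$ bound the jumps of the chain in $\calP$ and in $\calC$. By Lemma \ref{drift},
$$\matE\Big[\sum_{n\geq0} e^{-ad_\calP(x,X^y_n)}\Big]\leq\sum_{n\geq0}\min\big\{e^{-a(d_\calP(x,y)-Jn)},\ e^{-acn}+Ce^{-cn}\big\}.$$
The right-hand side tends to $0$ as $d_\calP(x,y)\to\infty$. By Lemma \ref{div} and Markov's inequality, there is $R$ so that $d_\calP(x,y)\geq R$ implies
\begin{equation}\label{stay}
\matP\big[\langle y,X^y_n\rangle_x>R_0+2D\text{ for all }n\big]\geq 1/2.
\end{equation}
Take $u_1,u_2$ from Lemma \ref{compare}(2) for this $R$. By \eqref{ultra}, one of the points $y=xu_i$ satisfies $\langle z,y\rangle_x\leq R_0+D$. With probability bounded below, the chain goes from $x$ to $y$ in a bounded number of steps and the event in \eqref{stay} then occurs. During the first part, $(z|X^x_n)_x$ is bounded because the jumps are. Afterwards, \eqref{ultra} forces $\langle z,X^x_n\rangle_x\leq R_0+2D$, and Lemma \ref{compare}(1) applies. This proves \eqref{escape}.

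Now stop the chain at the first time that $(z|X_n^x)_x\geq t$, and call its position $y$. Then $(z|y)_x\leq t+J$. The triangle inequality gives $(z|w)_x\leq (z|y)_x+(z|w)_y$ for every $w$. Applying \eqref{escape} at $y$, we get
$$\matP\Big[\sup_n\,(z|X^x_n)_x> t+J+C_1\Big]\leq(1-c_1)\,\matP\Big[\sup_n\,(z|X^x_n)_x\geq t\Big],$$
and the lemma follows by iteration.
\end{proof}

\subsection{Proof of Theorem \ref{main}(1)}

The passage from bounded backtracking to linear progress is as in \cite{MS,GS}. By Lemma \ref{proj} there is $C_2$ with $\matE[\sup_n(z|X_n^x)_x]\leq C_2$ for all $x,z$. Set $R=6C_2+2$, and let $\tau$ be the first time that $d_\calC(x,X^x_n)\geq R$.

Fix $u$ with $d_\calC(1,u)\geq 2R$. For any $y$, one of $y,yu$ is at distance at least $R$ from $x$ in $\calC$. By Definition \ref{tame}(3) there is therefore $m$, independent of $x$, with $\matP[\tau\leq m]\geq 1/2$. On this event
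$$d_\calC(x,X^x_m)\geq R-(x|X^x_m)_{X^x_\tau},$$
so that $\matE[d_\calC(x,X_m^x)]\geq R/2-C_2$. Hence, for all $x,z$,
$$\matE[d_\calC(z,X_m^x)]-d_\calC(z,x)=\matE[d_\calC(x,X^x_m)]-2\matE[(z|X_m^x)_x]\geq 1.$$
Thus $d_\calC(x,X^x_{jm})-j$ is a submartingale with bounded increments. Azuma's inequality gives linear progress at multiples of $m$, and hence at all times.\qed

\section{Trapping}\label{sec:trap}

In this section we prove Theorem \ref{trap}, in a form that will be used again for Theorem \ref{liouville}.

\begin{conv}\label{setup}
Let $G,H_0,H_1$ be as in Theorem \ref{trap}, and let $K$ be a subgroup that commutes with $H_0$. Let $T_i$ consist of a basis of $H_i$ and its inverses. Choose finite symmetric sets $S_0,S_1$ of non-trivial elements so that
\begin{itemize}
\item $S_i$ centralises $H_i$ and contains $T_{1-i}$,
\item $S=S_0\cup S_1$ generates $G$.
\end{itemize}
Note that $|S|\geq 8$. We use the word metric of $S$, and read the indices of $S_j$ and $H_j$ modulo $2$. After these choices are made, $L$ is a large integer and $\Lambda=2L$.
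\end{conv}

\subsection{A weighted length}

An \emph{expression} for $x\in G$ is a factorisation
$$x=\kappa\, u_1u_2\cdots u_k,$$
where $\kappa\in K$, $u_1$ is a word in $T_0$, and $u_j$ is a word in $S_j$ for $j\geq 2$. Words may be empty. The \emph{weight} of the expression is $\sum_j\Lambda^j|u_j|$, and $V(x)$ denotes the least weight of an expression for $x$. The function $V$ depends only on the coset $Kx$, and it vanishes exactly on $K$.

For each coset $Kx\neq K$ fix words $u_1,\dots,u_k$ realising the minimum, with $u_k$ non-empty. We call $k(x)=k$ the \emph{depth} of $x$, and we denote by $s(x)$ the inverse of the last letter of $u_k$. Note that $V(x)\geq\Lambda^{k(x)}$.

\begin{defn}
A \emph{repair} of $x\notin K$ is an element $xs(x)h$, where $h\in K$ if $k(x)=1$, and $h\in H_{k(x)}$ has length at most $L$ in the chosen basis if $k(x)\geq2$. A repair of $x\in K$ is any element of $K$.

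An element of $G$ is \emph{short} if it is the product, in either order, of a word in $S_0$ and a word in $S_1$ of total length at most $2L$.
\end{defn}

\begin{lemma}\label{weight}
Let $x\in G$ and let $e$ be short.
\begin{enumerate}
\item If $x\notin K$ and $y$ is a repair of $x$, then $V(y)\leq V(x)-\Lambda^{k(x)}/2$.
\item If $x\notin K$, then $V(xe)\leq V(x)+\Lambda^{k(x)+4}$.
\item If $x\in K$, then $V(xe)\leq\Lambda^5$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $k=k(x)$, and let $u_k'$ be $u_k$ without its last letter. The element $h$ commutes with $u_k'$. If $k=1$, then $y=(\kappa h)u_1'$ and the weight has dropped by $\Lambda$. If $k\geq2$, then
$$y=\kappa\,u_1\cdots u_{k-2}\,(u_{k-1}h)\,u_k'.$$
The basis of $H_k$ belongs to the alphabet allowed in position $k-1$, so this is an expression. The weight has dropped by at least $\Lambda^k-L\Lambda^{k-1}=\Lambda^k/2$.

(2) Append the two words forming $e$, after an empty word if parity requires it. They occupy positions at most $k+3$, so they add at most $2L\Lambda^{k+3}$ to the weight.

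(3) Put the two words in positions $2,3$ or $3,4$.
\end{proof}

\subsection{Return times}

\begin{defn}
A \emph{scheme} assigns to each $x\in G$ a set $F(x)$ of $3^L$ repairs of $x$, all different from $x$, so that
\begin{enumerate}
\item $x^{-1}y$ is short for each $y\in F(x)$,
\item each $y\in G$ belongs to $F(x)$ for at most $4|S|$ elements $x$.
\end{enumerate}
The \emph{graph of the scheme} is the simple graph obtained from the Cayley graph of $S$ by joining each $x$ to all elements of $F(x)$. A step from $x$ into $F(x)$ is called \emph{forward}.
\end{defn}

The graph of a scheme is an enlargement of $G$, and $x^{-1}y$ is short for all adjacent $x,y$. Each $x$ has at most $5|S|$ neighbours outside $F(x)$. So, at every vertex, the simple random walk fails to step forward with probability at most
$$\epsilon=5|S|\,3^{-L}.$$
What matters below is that $\epsilon$ decays faster than any power of $\Lambda$.

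\begin{prop}\label{return}
Fix an integer $q\geq 2$. If $L$ is large enough, then the following holds for every scheme. For each $x\in G$, the first time $\tau\geq0$ at which the simple random walk from $x$ is in $K$ satisfies $\matE[\tau^q]\leq V(x)^q$.
\end{prop}

\begin{proof}
Set $W_n=V(X_n)+n$. Suppose that $X_n\notin K$ has depth $k$, so that $W_n\geq\Lambda^k$. By Lemma \ref{weight}, a forward step lowers $W_n$ by at least $\Lambda^k/2-1\geq\Lambda^k/4$. Hence it lowers $W_n^q$ by at least $\Lambda^kW_n^{q-1}/4$.

Any other step raises $W_n$ by at most $2\Lambda^{k+4}$, to a value at most $3\Lambda^4W_n$. Hence it raises $W_n^q$ by at most $q(3\Lambda^4)^q\Lambda^kW_n^{q-1}$. So the conditional expectation of $W_{n+1}^q-W_n^q$ is at most
$$\Lambda^kW_n^{q-1}\Big(\epsilon\, q(3\Lambda^4)^q-\frac{1-\epsilon}{4}\Big),$$
which is negative for large $L$. Thus $W^q_{\min\{n,\tau\}}$ is a supermartingale, and $\matE[\min\{n,\tau\}^q]\leq V(x)^q$ for all $n$.
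\end{proof}

\subsection{Proof of Theorem \ref{trap}}\label{prooftrap}

For an element $h$ of a free group of rank $2$ with a fixed basis, let $D(h)$ be the set of reduced words obtained by appending $L$ letters to the reduced word for $h$. There are $3^L$ of them if $h\neq1$; for $h=1$ we keep only $3^L$. The sets $D(h)$ are pairwise disjoint.

Choose a representative of each left coset of $H_i$. If $y=\gamma h$, with $\gamma$ a representative and $h\in H_i$, put $D_i(y)=\gamma D(h)$. For each $i$ the sets $D_i(y)$, $y\in G$, are pairwise disjoint.

Take $K=H_1$, and define
$$F(x)=D_{k(x)}(xs(x))\ \text{ for } x\notin K,\qquad F(x)=D_1(x)\ \text{ for }x\in K,$$
with the index read modulo $2$. These sets consist of repairs of $x$ that differ from $x$ by non-trivial short elements. A given $y$ lies in at most two sets $D_i(y')$, and each $y'$ arises from at most $|S|+1$ elements $x$. So $F$ is a scheme.

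We apply Proposition \ref{return} with an integer $q\geq k+2$. From $x\in K$ the walk leaves $K$ with probability at most $\epsilon$, and it then lands at a point where $V\leq\Lambda^5$. By Markov's inequality,
$$\matP[X^x_1,\dots,X^x_m\notin K]\leq\epsilon\Lambda^{5q}m^{-q}.$$
Now start the walk at $1$. If $d(X_n,K)\geq t$ and the last visit to $K$ before time $n$ happened at time $n-m$, then $m\geq t/\Lambda$. Summing over $m$,
$$\matP[d(X_n,K)\geq t]\leq\epsilon\Lambda^{5q}\sum_{m\geq t/\Lambda}m^{-q}\leq 2\epsilon\Lambda^{6q}\,t^{-(q-2)}.$$
The coefficient tends to $0$ as $L\to\infty$. Since $S$ does not depend on $L$, the theorem follows for any given word metric.\qed

\subsection{Proof of Theorem \ref{main}(2)}\label{gens}

We use the standard generators of $\calM(\Sigma_{g,p})$, see \cite{LP} and \cite[Section 4.4]{FM}. Let $\sigma_1,\dots,\sigma_{p-1}$ be the half-twists along a chain of arcs through the punctures. They generate when $g=0$. For $g\geq 1$ one adds the Dehn twists about the following curves:
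\begin{itemize}
\item a chain $c_1,\dots,c_{2g}$, in which consecutive curves meet once and the other pairs are disjoint;
\item if $g\geq2$, the Humphries curve $c_0$, which meets only $c_4$;
\item if $p\geq1$, a curve $c_1'$ which meets only $c_2$ and bounds with $c_1$ an annulus containing just the first puncture.
\end{itemize}
The arcs miss all these curves, except that the first arc crosses $c_1'$ once. For $g\geq3$ we extend the chain by a curve $c_{2g+1}$ that meets only $c_{2g}$ and misses the arcs.

Denote a Dehn twist by the name of its curve. Let $H_0$ and $H_1$ be generated by large even powers of the elements in the table.
\begin{center}
\begin{tabular}{l|c|c}
 & $H_0$ & $H_1$\\ \hline
$g\geq3$ & $c_1,\ c_2$ & $c_{2g},\ c_{2g+1}$\\
$g=2,\ p\geq2$ & $c_1',\ \sigma_1$ & $c_4,\ c_0$\\
$g=1,\ p\geq4$ & $c_1,\ c_2$ & $\sigma_2,\ \sigma_3$\\
$g=0,\ p\geq7$ & $\sigma_1,\ \sigma_2$ & $\sigma_5,\ \sigma_6$
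\end{tabular}
\end{center}
The rows cover all surfaces in the statement. Each $H_i$ is generated by large powers of twists about two intersecting curves, so it is free by ping-pong. In each row, $H_0$ and $H_1$ have disjoint supports, and the support of every generator of $\calM(\Sigma)$ misses one of the two. So Theorem \ref{trap} applies.

Let $o$ be one of the two curves defining $H_0$. It is fixed by $H_1$, so $d_{\calC(\Sigma)}(o,xo)\leq Cd(x,H_1)$ for all $x$. Taking $k=2$ and $\delta$ small gives both estimates.\qed

\subsection{Other examples}\label{other}

Let $F_n=\langle x_1,\dots,x_n\rangle$ with $n\geq5$. Choose free subgroups $H_0<Aut\langle x_1,x_2\rangle$ and $H_1<Aut\langle x_{n-1},x_n\rangle$ of rank $2$ that act faithfully on homology. Their centralisers in $Aut(F_n)$ contain $Aut\langle x_3,\dots,x_n\rangle$ and $Aut\langle x_1,\dots,x_{n-2}\rangle$. Between them, these contain all adjacent transpositions of the basis, an inversion and a Nielsen transvection, so they generate. Thus Theorem \ref{trap} applies to $Aut(F_n)$ and to $Out(F_n)$. The same two blocks work for $SL_n(\Z)$, which is generated by the elementary matrices $e_{i,i\pm1}$.

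\section{Bounded harmonic functions}

We deduce Theorem \ref{liouville} from the following statement.

\begin{thm}\label{liougen}
Let $G,H_0,H_1$ be as in Theorem \ref{trap}. Suppose that there are free subgroups $A,B$ of rank $2$ so that
\begin{enumerate}
\item $A,B,H_0$ commute pairwise, and $A\times B\times H_0$ is undistorted in $G$,
\item no non-trivial element of $H_0$ or $H_1$ is conjugate into $A\times B$.
\end{enumerate}
Then $G$ has a Liouville enlargement.
\end{thm}

We use Convention \ref{setup} with $K=A\times B$, and we include bases of $A$ and $B$ in $S_0$. Elements of $K\times H_0$ are written $(a,b,w)$. All elements of depth one lie in this subgroup. The \emph{level} of $(a,b,w)$ is $N(a,b,w)=|a|+|b|$, where lengths are taken in the bases.

\subsection{The schemes}

We first need a way to erase letters that has the same multiplicity everywhere, including at the identity.

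\begin{lemma}\label{erase}
A free group of rank $2$ has an exactly $3$-to-$1$ self-map $b\mapsto b^-$ that fixes $1$ and moves each element by at most $3$. Moreover, the number $ht(b)$ of iterations needed to take $b$ to $1$ is $|b|$ or $|b|+1$.
\end{lemma}

\begin{proof}
Subdivide an edge at $1$ of the Cayley tree by a new vertex $*$. The map that fixes $*$ and moves every other vertex one step towards $*$ is exactly $3$-to-$1$. Choose a ray $*,1,r_1,r_2,\dots$ in the subdivided tree. Shifting this ray outwards by one step, and fixing all other vertices, is a bijection from the new vertex set to the group. Transport the map by this bijection.
\end{proof}

By hypothesis (2), $K$ acts freely on the set of left cosets of $H_i$. So the coset representatives in Subsection \ref{prooftrap} can be chosen to make $D_i(\kappa y)=\kappa D_i(y)$ for all $\kappa\in K$.

Suppose that each level has been given a \emph{type}, $A$ or $B$. For $x$ of depth at least $2$, set $F(x)=D_{k(x)}(xs(x))$ as before. If $x=(a,b,w)$ has a level of type $A$, set
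$$F(x)=\begin{cases}\{(a',b^-,1):a'\in D(a)\}&\text{if }x\in K,\\ \{(a',b,ws(x)):a'\in D(a)\}&\text{if $x$ has depth one.}\end{cases}$$
For type $B$, exchange the roles of the first two coordinates. Each $y$ lies in at most $2|S|+2\cdot3+2\cdot4\leq4|S|$ of the sets $F(x)$, so this is a scheme. Let $\Gamma_A$ and $\Gamma_B$ be the graphs obtained when all levels have type $A$, respectively $B$.

We say that a walk \emph{sees} level $R$ when it is within distance $2L$ of an element of $K\times H_0$ of level $R$. The transition probabilities at a vertex depend only on the types of the levels seen from it. By hypothesis (1) there is an integer $r=O(L)$ so that elements of $K\times H_0$ at distance at most $2Lj$ in $G$ are at distance at most $rj$ in $A\times B\times H_0$.

\subsection{The walk on $K$}

Start the walk in $K$. By Proposition \ref{return} it visits $K$ infinitely often; let $Y_0,Y_1,\dots$ be its positions at the successive visits. If the step leaving $Y_{j-1}$ is forward, set $\zeta_j=0$. In that case the step ends at $Y_j$ and raises the level by an amount between $L-3$ and $L+3$.

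Otherwise, let $\zeta_j$ be $r+1$ times the number of steps from $Y_{j-1}$ to $Y_j$. Then the level, and the value of $ht$ on each coordinate, change by at most $\zeta_j$. All levels seen on the way are within $\zeta_j+r$ of $N(Y_{j-1})$.

Let $E_m$ be the event $\zeta_1+\dots+\zeta_m\leq m/10$.

\begin{lemma}\label{legs}
If $L$ is large enough, the following hold for any choice of types and any $Y_0\in K$.
\begin{enumerate}
\item $\matP[E_m]\geq 1-1/(8m^2)$.
\item On $E_m$, all levels seen up to the visit $Y_m$ are at most $N(Y_0)+2Lm+r$.
\item With probability at least $3/4$, no level below $N(Y_0)-r$ is ever seen.
\item The expected number of $j$ for which $Y_j$ has a given level is at most $4/3$. In particular $N(Y_j)\to\infty$ almost surely.
\item In $\Gamma_A$, on $E_m$, there are at most $ht(b_0)+m/5$ indices $j<m$ with $Y_j\notin A$, where $b_0$ is the $B$-coordinate of $Y_0$. The symmetric statement holds in $\Gamma_B$.
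\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Proposition \ref{return} with $q=4$ and Lemma \ref{weight}(3), the expectation of $\zeta_j^4$ given the walk up to $Y_{j-1}$ is at most
$$\delta=\epsilon(r+1)^4(1+\Lambda^5)^4,$$
which tends to $0$ as $L\to\infty$. In particular we may assume that the conditional means of the $\zeta_j$ are at most $1/20$. Subtracting these means from $\zeta_1+\dots+\zeta_m$ gives a martingale. By Burkholder's inequality its fourth moment is at most $C\delta m^2$, with $C$ universal. Markov's inequality now gives (1).

(2) This follows from the bounds stated before the lemma.

(3), (4) On $E_m$, at least $9m/10$ of $\zeta_1,\dots,\zeta_m$ vanish, so $N(Y_m)\geq N(Y_0)+m$. By (1), all the $E_m$ hold simultaneously with probability at least $3/4$. In that case the sequence $Y_j$ never returns to its initial level, which gives (4) by the Markov property. Also, $\zeta_1=0$, and $\zeta_m\leq m-1$ for $m\geq 2$, which gives (3).

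(5) A forward step from $Y_j\notin A$ lowers the value of $ht$ on the $B$-coordinate by one, and no forward step raises it. On $E_m$ there are thus at most $ht(b_0)+m/10$ forward steps from such $Y_j$ with $j<m$. At most $m/10$ indices $j<m$ are followed by a step that is not forward.
\end{proof}

From now on $L$ is fixed.

\begin{lemma}\label{approach}
There is $t_0$ with the following properties.
\begin{enumerate}
\item For any choice of types and any $R>N(Y_0)$, with probability at least $3/4$ some $Y_j$ has level in $(R-t_0,R)$.
\item For each $Y_0\in K$ and all sufficiently large $R$, with probability at least $1/2$ the walk on $\Gamma_B$ visits $B$ at a level in $(R-t_0,R)$ before it sees any level $\geq R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $t_0>\max\{8L,2r\}$. Consider a visit to $K$ at level $R-t$, where $t\geq t_0$, and put $m=\lfloor t/(4L)\rfloor\geq 2$. Call the visit \emph{regular} if $E_m$ holds for the walk restarted there. By Lemma \ref{legs}(1) and (4), the expected number of irregular visits is at most
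$$\sum_{t\geq t_0}\frac{1}{6\lfloor t/(4L)\rfloor^2},$$
which is at most $1/4$ for large $t_0$. So, with probability at least $3/4$, all visits at levels $\leq R-t_0$ are regular.

After a regular visit, no level $\geq R$ is seen up to the $m$-th following visit, because $2Lm+r<t$. As $N(Y_j)\to\infty$, this proves (1).

In $\Gamma_B$, Lemma \ref{legs}(5) shows that a regular visit to $B$ is followed by another visit to $B$ within the next $m$ visits to $K$. Moreover, $E_m$ almost surely holds for all large $m$, so the walk almost surely reaches $B$. If $R$ is large, with probability at least $3/4$ it does so before seeing any level $\geq R$. If in addition all visits are regular, the walk keeps returning to $B$, without seeing such a level, until it does so at a level greater than $R-t_0$. This proves (2).
\end{proof}

\begin{lemma}\label{couple}
Simple random walks on $\Gamma_A$ started at any two points of $B$ can be coupled so that they almost surely meet.
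\end{lemma}

\begin{proof}
Call an edge \emph{erasing} if it joins some $x\in K$ to a point of $F(x)$. Every other edge with both ends in $K$ is an edge of the Cayley graph. As $L$ is large, no edge of the Cayley graph is erasing. The non-erasing edges form a set invariant under left multiplication by $B$.

The erasing edges at $(a,b,1)$ are as follows. There is one edge to a point with $A$-coordinate $a'$ for each $a'\in D(a)$. If $a\in D(a_0)$ for some $a_0$, there are also exactly three edges to points with $A$-coordinate $a_0$, by Lemma \ref{erase}. This description does not depend on $b$.

Hence, whenever $Bx=Bx'$, there is a bijection between the neighbours of $x$ and those of $x'$ that preserves right cosets of $B$. We use these bijections to couple the walks so that they always lie in the same coset. They then visit $K$ at the same times and with the same $A$-coordinate.

Almost surely $E_m$ holds for both walks and all large $m$. By Lemma \ref{legs}(5), for each walk the set of $j$ with $Y_j\in A$ has lower density at least $4/5$. The two sets intersect, and at such a visit the walks are at the same vertex.
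\end{proof}

\subsection{Proof of Theorem \ref{liougen}}

We choose $0=R_0<R_1<\cdots$ inductively. The levels in $[R_n,R_{n+1})$ get type $A$ for even $n$ and type $B$ for odd $n$. Let $\Gamma$ be the resulting graph.

For odd $n$, let
$$U_n=\{z\in K: R_n+r\leq N(z)\leq R_n+r+t_0\}.$$
This set is finite. Choose $R_{n+1}$ so that Lemma \ref{approach}(2) holds with $R=R_{n+1}$ for all starting points in $U_n$.

For even $n$, let
$$Z_n=\{z\in B: N(z)=R_n+r\}.$$
This set is finite too. Choose $R_{n+1}$ so that, for any two points of $Z_n$, the coupled walks of Lemma \ref{couple} meet with probability at least $3/4$ before either sees a level $\geq R_{n+1}$.

Suppose that $f$ is a non-constant bounded harmonic function on $\Gamma$, normalised so that $\inf f=0$ and $\sup f=1$. Let $n$ be even. The walk on $\Gamma$ agrees with the walk on $\Gamma_A$ as long as it sees only levels in $[R_n,R_{n+1})$. By Lemma \ref{legs}(3), walks on $\Gamma$ from $z,z'\in Z_n$ can therefore be coupled to meet with probability at least $3/4-1/4-1/4$. Hence
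\begin{equation}\label{osc}
|f(z)-f(z')|\leq 3/4\quad\text{for all }z,z'\in Z_n.
\end{equation}

Next, we claim that there is $c>0$ so that, for all even $n\geq 2$ and all $x\in K$ with $N(x)<R_{n-1}$, the walk on $\Gamma$ from $x$ hits $Z_n$ with probability at least $c$. Indeed, it hits $U_{n-1}$ with probability at least $3/4$ by Lemma \ref{approach}(1). From there it reaches $B$ at a level in $(R_n-t_0,R_n)$ with probability at least $1/2-1/4$, by the choice of $R_n$ and Lemma \ref{legs}(3). From such a point, at most $t_0+r$ edges of the Cayley graph lead to $Z_n$. As $\Gamma$ has bounded valence, the claim follows.

The walk reaches $K$ from every vertex almost surely, so $f$ has infimum $0$ and supremum $1$ on $K$. Choose $x,x'\in K$ with $f(x)<c/10$ and $1-f(x')<c/10$, and take $n$ even and large. Optional stopping for the non-negative harmonic functions $f$ and $1-f$ gives $z,z'\in Z_n$ with $f(z)<1/10$ and $f(z')>9/10$. This contradicts \eqref{osc}.\qed

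\subsection{Proof of Theorem \ref{liouville}}

We first find Schottky subgroups $W,U<SL_2(\Z)$ of rank $2$ so that no non-trivial element of $W$ is conjugate in $GL_2(\Z)$ into $U$. Let $W$ be any such Schottky subgroup. The axes of its elements project into a compact subset $Q$ of $\mathbb{H}^2/PGL_2(\Z)$. Choose a hyperbolic $u\in SL_2(\Z)$ whose projected axis leaves the $1$-neighbourhood of $Q$, and a conjugate $u'$ with a different axis. Let $U$ be generated by large powers of $u$ and $u'$. Then $U$ is Schottky, and the axis of each of its non-trivial elements follows a translate of the axis of $u$, within distance $1$, for a full period. So its projection leaves $Q$, as required.

Each group $G$ in the theorem has a natural representation $\psi$ on a lattice: the first homology of the closed surface, the abelianisation of $F_n$, or $\Z^n$. There are pairwise commuting subgroups $P_0,P_1,P_2<G$ and a splitting $\Z^2\oplus\Z^2\oplus\Z^2\oplus\Z^l$ of the lattice with two properties. First, $P_i$ acts as $SL_2(\Z)$ on its own copy of $\Z^2$ and trivially on the other summands. Second, the centralisers of $P_0$ and $P_1$ generate $G$.

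For mapping class groups, take the classes supported on three disjoint one-holed tori. The first two are neighbourhoods of $c_1\cup c_2$ and $c_{2g}\cup c_{2g+1}$ from Subsection \ref{gens}, and the third exists because $g\geq3$. For the other groups, use the pairs of indices $\{1,2\}$, $\{n-1,n\}$, $\{3,4\}$ and Subsection \ref{other}.

Lift $W$ isomorphically to $H_0<P_0$ and $H_1<P_1$, and lift $U$ to $A<P_1$ and $B<P_2$. In a Schottky group, the logarithm of the norm grows linearly with word length. Since $\log\|\psi(g)\|\leq C|g|$ on $G$, the subgroup $A\times B\times H_0$ is undistorted.

Finally, suppose that a non-trivial $h\in H_i$ is conjugate to $ab$, with $a\in A$ and $b\in B$. The map $\psi(h)-I$ has rank $2$, so exactly one of $a,b$ is non-trivial. Restrict $\psi(h)$ and $\psi(ab)$ to the primitive sublattices spanned by the images of $\psi(h)-I$ and $\psi(ab)-I$. We get a conjugacy in $GL_2(\Z)$ between non-trivial elements of $W$ and $U$, which is impossible. So Theorem \ref{liougen} applies.\qed

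\end{document}
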